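\documentclass{elsart}
\usepackage{latexsym,cite,amsmath,amssymb}

\begin{document}
\begin{frontmatter}

\title{The Goldstone singularity in the equation of state of the
three-dimensional XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at almost every temperature below $T_c$, the magnetization of
the XY model on the cubic lattice behaves as
$M=M_0+(M_0/\rho)^{3/2}H^{1/2}/(8\pi)+o(H^{1/2})$, where $\rho$ is the spin
stiffness. Combined with scaling, this fixes the universal amplitude of the
critical equation of state at the coexistence curve.
\end{abstract}

\begin{keyword}
XY model \sep equation of state \sep Goldstone bosons \sep correlation
inequalities
\PACS 05.50.+q \sep 64.60.Fr \sep 05.70.Jk \sep 75.10.Hk
\end{keyword}
\end{frontmatter}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\la}{\langle}
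\newcommand{\ra}{\rangle}
\newcommand{\Gh}{\widehat G}
\newcommand{\reff}[1]{(\ref{#1})}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\dem}{\smallskip\noindent{\em Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

The critical equation of state of the three-dimensional $O(N)$ models has been
studied by field theory, high-temperature series, and Monte Carlo simulations;
Ref.~\cite{review} reviews these approaches. In the scaling limit the field
$H$, the magnetization $M$, and the reduced temperature $t$ satisfy
\be
H=B_c^{-\delta}M^\delta f(x),\qquad\qquad x=t\,(M/B)^{-1/\beta},
\label{scal}
\ee
with $B_c$ and $B$ chosen so that $f(0)=1$ and $f(-1)=0$. For $N\ge2$, spin
waves are expected to give
\be
f(x)\approx c_f(1+x)^2
\label{coex}
\ee
near the coexistence curve. In other words, $M$ should exceed the spontaneous
magnetization $M_0$ by a term of order $H^{1/2}$. Campostrini {\em et al.}
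\cite{CHPRV} take this singularity as an input of their parametric
representations and fix the free parameters in the high-temperature phase. The
amplitude is then only roughly determined: for $N=2$ the method gives
$c_f=4(2)$ \cite{review}. Here we prove the square-root law for the XY model,
with its exact amplitude, and we use it to determine $c_f$.

The law goes back to Holstein and Primakoff \cite{HP}. Its amplitude has been
predicted by renormalization-group, hydrodynamic, and effective-Lagrangian
arguments \cite{BW,PP,FBJ,HL}. All of these assume that the spin waves are the
only source of the singularity. Rigorous results are much weaker. The
longitudinal susceptibility $\chi_L$ is known to diverge at least as $H^{-1/2}$
\cite{LP,DN}. The general upper bound is $\chi_L\le M/H$, which gives no rate
for $M-M_0$. More is known about correlations in zero field at very low
temperature \cite{BO,DW}. The sharpest such result, for the Villain model,
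determines the decay of the longitudinal correlation up to a power of a
logarithm \cite{DW}. We know of no earlier proof that $M-M_0=O(H^{1/2})$ for
the XY model, at any positive temperature.

We consider angles $\varphi_x$, $x\in\mathbb Z^3$, with weight
\[
\exp\Big[J\sum_{\la xy\ra}\cos(\varphi_x-\varphi_y)+H\sum_x\cos\varphi_x\Big],
\qquad H>0 .
\]
We set $s_x=\cos\varphi_x$ and $\tau_x=\sin\varphi_x$, and write
$\la\,\cdot\,;\,\cdot\,\ra$ for the covariance. Then $M=\la s_0\ra$,
$M_0=\lim_{H\to0}M$, and $J_c=\inf\{J:M_0>0\}$. The two-point functions are
$G_L(x)=\la s_0;s_x\ra$ and $G_T(x)=\la\tau_0\tau_x\ra$, and
$\chi_L=\sum_xG_L(x)$. As usual, the stiffness $\rho$ is defined by the residue
of the Goldstone pole in the Fourier transform of $G_T$:
\be
\frac{M_0^2}{\rho}=\lim_{p\to0}\,\lim_{H\to0}\;p^2\,\Gh_T(p,0,0).
\label{stiff}
\ee
We show below that this limit exists for all $J>J_c$, with
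$JM_0^2\le\rho\le J$.

\stat{Theorem} {\em For Lebesgue-almost every $J>J_c$, as $H\to0$,
\be
M=M_0+\frac1{8\pi}\Big(\frac{M_0}{\rho}\Big)^{3/2}H^{1/2}+o(H^{1/2}).
\label{main}
\ee
Moreover,
\be
\int_0^H\Big|\chi_L(H')-\frac{(M_0/\rho)^{3/2}}{16\pi\sqrt{H'}}\Big|\,dH'
=o(H^{1/2}).
\label{mainchi}
\ee}

No small parameter is involved, so the result applies arbitrarily close to
$T_c$. The main step is a proof of the ``conservation of the modulus''
postulated by Patashinskii and Pokrovskii \cite{PP}: the fluctuations of $s_x$
are those of $-\bar\tau^2/2M$, where $\bar\tau$ is a block average of the
transverse spin. A correlation inequality lets us spread a local observable
over a block, at a cost measured by a derivative with respect to $J$. This
derivative is small for most $J$. After three such steps the block is so large
that the Lee--Yang theorem forces $\bar\tau$ to be Gaussian.

Throughout, $J$ lies in a compact interval $I\subset(J_c,\infty)$, $H\le1$, and
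$\xi=H^{-1/2}$. Constants $C$ may depend on $I$. We write $A\prec A'$ if
$|A|\le C_\epsilon\xi^\epsilon A'$ for every $\epsilon>0$. The letters $U,V,W$
denote finite linear forms $\sum_xU_x\varphi_x$ with integer coefficients, or
charges. We set $|U|=\sum_x|U_x|$ and $c(U)=\la\cos U\ra$. Constants may depend
on a bound for $|U|,|V|,|W|$, but never on the positions of the charges.

We use five classical facts. The last four hold on periodic lattices of even
side $L$.

\begin{itemize}
\item[(a)] For $H>0$ the translation-invariant Gibbs state is unique
\cite{MMP,LS}. It is the limit of periodic lattices, and also of cubes with
aligned boundary spins.

\item[(b)] $c(U)\ge0$ and $\la\cos U;\cos V\ra\ge0$ \cite{Ginibre}. Hence
$c(U)$ is nondecreasing in $J$ and $H$.

\item[(c)] If the field has nonnegative components along two orthogonal axes,
a product of spin components along one axis has nonpositive covariance with a
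product along the other \cite{KPV}. Axes at $\pm45^\circ$ to the field give
$G_L\le G_T$. Axes parallel and orthogonal to it give $\partial_HG_T\le0$.

\item[(d)] If $\sum_xk_x=0$, then
$\la\exp\sum_xk_xs_x\ra\le\exp[(k,(-\Delta)^{-1}k)/2J]$, and the same holds for
$\tau$ \cite{FSS}. Together with Mermin's inequality \cite{Mermin} and the Ward
identity $\Gh_T(0)=M/H$, this gives
\be
\frac{M^2}{J\hat p^2+MH}\le\Gh_T(p)\le\min\Big\{\frac1{J\hat p^2},\frac MH\Big\},
\qquad \hat p^2=2\sum_i(1-\cos p_i).
\label{ir}
\ee

\item[(e)] $\la\exp\sum_xk_x\tau_x\ra\ne0$ for complex $k_x$ with
$|{\rm Im}\,k_x|<H$. This is the Lee--Yang theorem for plane rotators
\cite{LS}.
\end{itemize}

By \reff{ir}, $\Gh_T(0)-\Gh_T(p)\le J\hat p^2\xi^4$. Taking the smallest
nonzero momenta and using $G_T\ge0$, we get $\sum_x|x|^2G_T(x)\le C\xi^4$.
H\"older's inequality then gives, uniformly in $L$,
\be
\sum_{|x|>R}G_T(x)^{1-\epsilon}\le C\xi^4R^{-3/2},\qquad
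0\le\epsilon\le\tfrac1{10},\quad R\ge1 .
\label{tail}
\ee
In particular \reff{ir} holds in infinite volume. There
$\Gh_T\le C/(p^2+H)$, and the Hausdorff--Young inequality yields
\be
\sum_xG_T(x)^{3-\epsilon}\le C_\epsilon\xi^\epsilon,\qquad 0<\epsilon\le1 .
\label{cube}
\ee
Let $v_x$ be the uniform probability on the cube $\{0,\dots,\ell-1\}^3$, and
let $\psi=\sum_xv_xe^{i\varphi_x}$. Then
\be
\sum_{x,y}v_xv_yG_T(x-y)\le C/\ell,\qquad\qquad
\la|\psi-M|^k\ra\le C_k\,\ell^{-k/2}.
\label{block}
\ee
The first bound follows from \reff{ir}. For the second, apply (d) to multiples
of $v-L^{-3}$ and let $L\to\infty$. The volume averages of $s$ and $\tau$ have
variance at most $\xi^2L^{-3}$, so they converge to $M$ and $0$.

We now derive the correlation inequality. Following Ginibre \cite{Ginibre}, we
write two independent copies of the periodic system as $\varphi=\alpha-\gamma$
and $\varphi'=\alpha+\gamma$. The weight of $(\alpha,\gamma)$ is
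\[
\exp\Big[2J\sum_{\la xy\ra}\cos(\alpha_x-\alpha_y)\cos(\gamma_x-\gamma_y)
+2H\sum_x\cos\alpha_x\cos\gamma_x\Big].
\]
Expanding the exponential shows that the expectation $(F,F')$ of
$F(\alpha)F'(\gamma)$ is a positive semidefinite symmetric form on real
functions. Since
\[
(\cos(U+V),\cos(U-V))=c(U)c(V),
\]
the Schwarz inequality gives $c(U)^2c(V)^2\le c(U+V)c(U-V)\le c(U+V)$. By
induction, $c(U)$ is bounded below by a positive constant that depends only on
$I$ and $|U|$. We may therefore define
\[
e(U)=\frac{\cos U}{c(U)},\qquad\qquad \lambda_W(U)=\la\cos W;e(U)\ra .
\]
For real, finitely supported weights $v$ we also define
\be
T=\sum_{x,y}v_xv_y\,\big[c(Q)\cos P-c(P)\cos Q\big],\qquad
P=\varphi_x+\varphi_y,\quad Q=\varphi_x-\varphi_y .
\label{defT}
\ee
With $K(x-y)=\la s_xs_y\ra=M^2+G_L(x-y)$, this reads
\be
T=2\sum_{x,y}v_xv_y\,\big[G_T(x-y)\,s_xs_y-K(x-y)\,\tau_x\tau_y\big].
\label{T2}
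\ee

\stat{Lemma 1} {\em The functional $\omega=\la\cos W;\,\cdot\,\ra$, and any sum
of such functionals, satisfies
\be
c(U)^2c(V)^2\,\big[\omega(e(U)-e(V))\big]^2\le
\omega(\cos(U+V))\;\omega(\cos(U-V)).
\label{ineqA}
\ee
Moreover $\la T;\cos U\ra\ge0$, and
\be
c(U)^2c(V)^2\,\big[\la T;e(U)-e(V)\ra+r\big]^2\le
\la T;\cos(U+V)\ra\,\la T;\cos(U-V)\ra ,
\label{ineqB}
\ee
where
$r=\sum_{x,y}v_xv_y[\lambda_P(U)\lambda_Q(V)-\lambda_Q(U)\lambda_P(V)]$.}

\dem For a real function $F$, set
$\Phi(U,V)=2\,(F\sin(U+V),F\sin(U-V))$. Then
\[
\Phi(U,0)\ge0,\qquad\qquad \Phi(U,V)^2\le\Phi(U+V,0)\,\Phi(U-V,0).
\]
Let a prime denote evaluation on $\varphi'$. By the product formula for sines,
$\Phi(U,V)$ is the expectation of
\[
F(\alpha)F(\gamma)\,\big[\cos(U+V')-\cos(U'+V)\big].
\]
If $F(\alpha)F(\gamma)$ is even in $\varphi$, the bracket may be replaced by
$\cos U\cos V'-\cos U'\cos V$.

Take first $F=\sin W$. Then $F(\alpha)F(\gamma)=\frac12(\cos W-\cos W')$, and
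\[
\Phi(U,V)=c(U)c(V)\,[\lambda_W(U)-\lambda_W(V)].
\]
This proves \reff{ineqA} for one $W$. It extends to sums by the Schwarz
inequality.

Take next $F=\sum_xv_x\sin2\varphi_x$. Then
\[
F(\alpha)F(\gamma)=\Big(\sum_xv_xs_x\tau'_x\Big)^2-\Big(\sum_xv_x\tau_xs'_x\Big)^2
=\frac12\sum_{x,y}v_xv_y(\cos P\cos Q'-\cos Q\cos P').
\]
Consequently,
\begin{align*}
\frac{\Phi(U,V)}{c(U)c(V)}=\sum_{x,y}v_xv_y\Big\{
&[c(P)+\lambda_P(U)]\,[c(Q)+\lambda_Q(V)]\\[-2mm]
-\,&[c(Q)+\lambda_Q(U)]\,[c(P)+\lambda_P(V)]\Big\},
\end{align*}
which equals $\la T;e(U)-e(V)\ra+r$. For $V=0$ we have $r=0$, so that
$\Phi(U,0)=\la T;\cos U\ra$. \fin

Inequality \reff{ineqA} is a quantitative form of inequalities used to classify
Gibbs states in Refs.~\cite{Leb,MMP}. A similar use of the Schwarz inequality
appears in Ref.~\cite{RS} for Gaussian measures on lattices.

For local observables we set
\[
[A,A']=\sum_z\la A;A'_z\ra,\qquad\qquad \|A\|^2=[A,A],
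\]
where $A'_z$ is the translate of $A'$ by $z$. This form is symmetric and
positive semidefinite, and it vanishes on constants. We have
$\|s_0\|^2=\chi_L$. Let $E$ be the sum of $\cos(\varphi_0-\varphi_y)$ over the
three neighbors $y$ of the origin in the positive directions, and let
$X=\chi_L+\xi\le2\xi^2$.

\stat{Lemma 2} {\em For every small $\epsilon>0$,
\be
0\le\la\cos U;\cos V\ra\le C_\epsilon
\max_{x\in{\rm supp}\,U,\ y\in{\rm supp}\,V}G_L(x-y)^{1-\epsilon}.
\label{cov}
\ee
Furthermore,
\be
[\cos U,\cos V]\prec X,\qquad\qquad [E,\cos U]\prec1+\partial_JM .
\label{sizes}
\ee}

\dem Let $\omega$ be as in \reff{ineqA}. Let $R_k$ be the supremum of
$\omega(\cos U)$ over all $U$ with $|U|\le k$ supported in a given set. Build
$U$ by adding one unit charge at a time. At each step $U-V=\pm\varphi_x$ and
$|U+V|\le2k$, so \reff{ineqA} gives $R_k\le C_k(R_1R_{2k})^{1/2}$. Iterating
$j$ times,
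\be
R_k\le C_{k,j}\,R_1^{1-2^{-j}}\,(R_{2^jk})^{2^{-j}} .
\label{iter}
\ee
For $\omega=\la\cos V;\,\cdot\,\ra$ every $R_k$ is at most $1$. Applying
\reff{iter} to $U$ and then to $V$ gives \reff{cov}.

This argument also holds on large periodic lattices. By \reff{cov} and
\reff{tail} we may thus let $L\to\infty$ in all sums of covariances. In
particular $\partial_Hc(U)=[s_0,\cos U]$ and $\partial_Jc(U)=[E,\cos U]$.

H\"older's inequality for $|x|\le\xi^4$ and \reff{tail} for $|x|>\xi^4$ give
\[
\sum_xG_L(x)^{1-\epsilon}\le C\xi^{12\epsilon}\chi_L^{1-\epsilon}+C .
\]
This proves the first bound in \reff{sizes}. For the second, use \reff{iter}
with $\omega=[E,\,\cdot\,]$, for which $R_1=\partial_JM$ and
$R_k\le C_k\xi^3$. \fin

We now fix four block sizes,
\[
\ell_j=\lceil\xi^{y_j}\rceil,\qquad\qquad
(y_0,y_1,y_2,y_3)=(0,\ 0.48,\ 0.72,\ 0.84).
\]
They are chosen so that
\be
y_j-y_i/2\le0.48\quad\mbox{for } j\le i+1,\qquad\qquad 6(1-y_3)<1 .
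\label{expo}
\ee
Let $T_j$ be the observable \reff{defT} with $v$ uniform on the cube of side
$\ell_j$. All errors will be measured by
\[
a=1+\partial_JM+\sum_{j=0}^3\ell_j\,[T_j,E],\qquad\qquad
Y=X+a\,\xi^{0.98}.
\]
Every term in $a$ is nonnegative by (b) and Lemma 1. We write $o(Y)$ for a
quantity whose ratio to $Y$ tends to zero with $H$, uniformly in $J\in I$. The
next lemma is the only place where a null set of couplings is discarded.

\stat{Lemma 3} {\em For almost every $J\in I$,
\be
\int_0^Ha\,\xi^{0.98}\,dH'=o(H^{1/2}),
\label{good}
\ee
where $a$ and $\xi$ are evaluated at the field $H'$.}

\dem By \reff{T2},
\[
[T_j,E]=\sum_{x,y}v_xv_y\,\big[4G_T\,\partial_JK-2\,\partial_J(KG_T)\big](x-y).
\]
By \reff{sizes}, $\partial_JK\prec1+\partial_JM$ uniformly in $x-y$. Also
$\int_I\partial_JM\,dJ\le1$. Hence \reff{block} gives
$\int_I[T_j,E]\,dJ\prec1/\ell_j$, and so $\int_Ia\,dJ\prec1$. By Fubini's
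theorem, $\int_0^1a\,\xi^{-0.02}\,dH/H$ is finite for almost every $J$. Since
$\xi^{0.98}=H^{1/2}\xi^{-0.02}/H$, this implies \reff{good}. \fin

Next we show that, within a block, only the total charge of a cosine matters.

\stat{Lemma 4} {\em Let $U$ have total charge $q$ and be supported in the cube
of side $\ell_j$. Then
\begin{align}
[\cos W,\ e(U)-e(q\varphi_0)]&=o(Y)\qquad\mbox{if } j\le1,\label{moveA}\\
[T_i,\ e(U)-e(q\varphi_0)]&=o(Y)\qquad\mbox{if } j\le i+1,\label{moveB}
\end{align}
uniformly in the positions of the charges.}

\dem Move the unit charges to the origin along lattice bonds. This takes at
most $3|U|\ell_j$ steps. In a step $U\to V$, $\cos(U-V)$ is a translate of one
of the three terms of $E$. By \reff{ineqA} and \reff{sizes},
\[
[\cos W,\,e(U)-e(V)]\prec(aX)^{1/2}.
\]
For $T_i$, we sum the square root of \reff{ineqB} over the translates of $v$
and use the Schwarz inequality. Since $[T_i,E]\le a/\ell_i$ and
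$[T_i,\cos(U+V)]\prec X$, the right-hand side contributes
$\prec(aX/\ell_i)^{1/2}$.

It remains to bound the sum of $|r|$ over the translates. The summand of $r$
can be written as
\[
[\lambda_P(U)-\lambda_P(V)]\,\lambda_Q(V)
-[\lambda_Q(U)-\lambda_Q(V)]\,\lambda_P(V).
\]
By \reff{ineqA} and the Schwarz inequality, the sum over translates $z$ of the
absolute value of the first term is at most
\[
C\,[\cos P,E]^{1/2}
\Big(\sum_z\lambda_{P_z}(U+V)\,\lambda_{Q_z}(V)^2\Big)^{1/2}.
\]
The first factor is $\prec a^{1/2}$ by \reff{sizes}. By \reff{cov}, each
$\lambda$ is bounded by a sum of boundedly many translates of
$CG_T^{1-\epsilon}$. H\"older's inequality and \reff{cube} then show that the
second factor is $\prec1$. The second term is treated in the same way.

Since $\ell_i\le2X$, one step therefore costs $\prec(aX/\ell_i)^{1/2}$. We
multiply by the number of steps and use \reff{expo}. In both \reff{moveA} and
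\reff{moveB} the total is $\prec\xi^{0.48}(aX)^{1/2}\le\xi^{-0.01}Y$. \fin

Let $n=e(2\varphi_0)$. If fluctuations act as small rigid rotations, the
response of $e(q\varphi_0)$ should be proportional to $q^2$. We need this for
$q=2$.

\stat{Lemma 5} $\|n-4s_0/M\|^2=o(Y)$.

\dem Take $W=\varphi_0$ or $W=2\varphi_0$. Set $\omega=[\cos W,\,\cdot\,]$ and
$\Lambda(q)=\omega(e(q\varphi_0))$. The function $\Lambda$ is even and
nonnegative, with $\Lambda(0)=0$ and $\Lambda(q)\prec X$.

Let $\psi$ be the block spin of side $\ell_1$. Let $A$ be a product of a fixed
number of factors $\psi$, $\psi^*$, $e^{\pm i\varphi_0}$, with total charge
$q$. Then ${\rm Re}\,A$ is a convex combination of cosines, and \reff{moveA}
gives
\be
\omega({\rm Re}\,A)=\la A\ra\,\Lambda(q)+o(Y).
\label{mono}
\ee
By \reff{block}, we may replace $\psi$ and $\psi^*$ by $M$ in $\la A\ra$, with
a further error $\prec\ell_1^{-1/2}X=o(Y)$.

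Consider now $A=\psi^q(\psi-M)^{50}$, where $\psi^q$ means $(\psi^*)^{|q|}$ if
$q<0$. In the sum defining $\omega({\rm Re}\,A)$, the translates with
$|z|\le C\xi^4$ contribute at most $C\xi^{12}\ell_1^{-25}\le C$, by
\reff{block}. The others contribute at most $C$, by \reff{cov} and
\reff{tail}. Expanding $A$ and using \reff{mono}, we obtain
\be
\sum_{k=0}^{50}(-1)^k\binom{50}{k}\Lambda(q+k)=o(Y)
\qquad\mbox{for each } q\in\mathbb Z .
\label{diff}
\ee

Next, take the square root of \reff{ineqA} with $U=q\varphi_0$ and
$V=\varphi_x$, and average over $x$ with weight $v_x$. The Schwarz inequality
and \reff{mono}, applied to $e^{iq\varphi_0}\psi$ and $e^{iq\varphi_0}\psi^*$,
give
\be
[\Lambda(q)-\Lambda(1)]^2\le[\Lambda(q+1)+o(Y)]\,[\Lambda(q-1)+o(Y)].
\label{quad}
\ee

We claim that $\Lambda(2)-4\Lambda(1)=o(Y+\Lambda(1))$. Suppose not. Then there
is a sequence with $H\to0$ along which the ratio of the left-hand side to
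$Y+\Lambda(1)$ stays away from zero. Along it, $Y$ is bounded by a constant
times $\Lambda_*=\max_{0\le q<50}\Lambda(q)$. By \reff{diff}, a subsequence of
$\Lambda/\Lambda_*$ converges on $\mathbb Z$ to a nonzero even polynomial
$w\ge0$ with $w(0)=0$. By \reff{quad},
\[
w(q)^2-w(q+1)w(q-1)\le2w(1)w(q).
\]
If $w$ has degree $d$, the left-hand side grows like a positive multiple of
$q^{2d-2}$, while the right-hand side is $O(q^d)$. Thus $d\le2$, and
$w(q)=w(1)q^2$ with $w(1)>0$. But then
$\Lambda(2)-4\Lambda(1)=o(\Lambda(1))$, a contradiction.

For $W=\varphi_0$ we have $\Lambda(1)=\chi_L/M=O(Y)$. The claim then gives
$[s_0,n]=O(Y)$, so that $\Lambda(1)=O(Y)$ for $W=2\varphi_0$ as well. Hence the
products of $n-4s_0/M$ with $s_0$ and with $n$ are both $o(Y)$. \fin

We can now prove the conservation of the modulus. From here on, $v$ is uniform
on the cube of side $\ell_3$ unless stated otherwise, and
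$\bar\tau=\sum_xv_x\tau_x$.

\stat{Lemma 6} $\|s_0+\bar\tau^2/2M\|^2=o(Y)$.

\dem Let $S_j=T_j/\kappa_j$, where $\kappa_j=\sum_{x,y}v_xv_yc(P)c(Q)$ is
computed on the cube of side $\ell_j$ and is bounded below. Then $S_j$ is a
convex combination of the observables $e(P)-e(Q)$. The forms $P$ and $Q$ have
total charges $2$ and $0$. Setting $d_j=S_j-n$, we get from \reff{moveB}
\[
[S_i,d_j]=o(Y)\qquad\mbox{for } j\le i+1 .
\]
By the symmetry of the form,
\[
[n,d_{j+1}]-[n,d_j]=[S_j,d_{j+1}]-[S_{j+1},d_j]=o(Y).
\]
Since $d_0$ is a constant, it follows that $[n,d_3]=o(Y)$. Therefore
\[
\|d_3\|^2=[S_3,d_3]-[n,d_3]=o(Y).
\]
By \reff{T2}, \reff{block}, and \reff{sizes}, we have
$\|T_3+2M^2\bar\tau^2\|\prec X^{1/2}/\ell_3$ and $\kappa_3=M^4+O(1/\ell_3)$.
Hence $\|n+2\bar\tau^2/M^2\|^2=o(Y)$, and Lemma 5 completes the proof. \fin

The norm of $\bar\tau^2$ is computed with the Lee--Yang theorem. By (e),
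$\log\la\exp\sum_xk_x\tau_x\ra$ is analytic in the polydisc $|k_x|<H$, where
its real part is at most $HL^3$. By the Borel--Carath\'eodory and Cauchy
inequalities, the joint cumulant of any four Fourier modes
$\hat\tau(p)=\sum_xe^{ipx}\tau_x$ is at most $CL^3H^{-3}$ in modulus.

For an even, finitely supported function $\eta$, let
$\Gamma_\eta=\sum_x\eta(x)\tau_0\tau_x$. The sum of its translates is
$L^{-3}\sum_p\hat\eta(p)|\hat\tau(p)|^2$. Separating the pairings from the
fourth cumulant and letting $L\to\infty$, we find
\be
[\Gamma_\eta,\Gamma_{\eta'}]=2\int_p\hat\eta\,\hat\eta'\,\Gh_T^2
+O\Big(\xi^6\int_p|\hat\eta|\int_p|\hat\eta'|\Big),
\label{wick}
\ee
where $\int_p=\int d^3p/(2\pi)^3$.

Up to translations, $\bar\tau^2$ is $\Gamma_\eta$ with $\hat\eta=|\hat v|^2$.
In this case $\int_p\hat\eta=\ell_3^{-3}$, so the error in \reff{wick} is
$O(\xi^{0.96})$. Moreover,
$\int_p(1-|\hat v|^4)\,\Gh_T^2\le C\ell_3$ by \reff{ir}. Thus
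\[
\|\bar\tau^2\|^2=2\mathcal B+o(\xi),\qquad\qquad
\mathcal B=\int_p\Gh_T^2\le C\xi .
\]
Lemma 6 now gives
\be
\chi_L=\frac{\mathcal B}{2M^2}+o(Y).
\label{bubble}
\ee
Absorbing the term $o(\chi_L)$, we obtain $Y\le C(\xi+a\xi^{0.98})$ for small
$H$. From now on we fix a coupling $J$ for which \reff{good} holds. Then
\be
\int_0^HY\,dH'=O(H^{1/2}).
\label{intY}
\ee
This already proves that $M-M_0=O(H^{1/2})$.

To find the amplitude we need the asymptotic behavior of $\mathcal B$. We first
compare $G_T$ with its zero-field limit $G_T^0$, which exists by (c). Use
$[T,s_0]\ge0$ with the weights $v_0=1$, $v_x=-1$, and all others zero. By
\reff{defT} and \reff{T2}, this inequality reads
\[
2G_T(x)\,\partial_HK(x)-2K(x)\,\partial_HG_T(x)\le\partial_Hc(2\varphi_0).
\]
The right-hand side is $O(Y)$ by Lemma 5. Since $\partial_HK\ge0$ and
$K\ge M_0^2$, integration over the field gives
\be
0\le G_T^0(x)-G_T(x)\le CH^{1/2}\qquad\mbox{for all } x .
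\label{zero}
\ee

\stat{Lemma 7} {\em For $\sigma>0$, let $g_H(p,\sigma)$ be $H\,\Gh_T(H^{1/2}p)$
with $\Gh_T$ evaluated at the field $\sigma H$. Then, locally uniformly as
$H\to0$,
\[
g_H(p,\sigma)\to\frac{M_0^2}{\rho p^2+M_0\sigma}.
\]}

\dem The bound on $\sum_x|x|^2G_T$ gives $|\nabla_pg_H|\le C\sigma^{-3/2}$. By
(c) and the Ward identity, $|\partial_H\Gh_T(p)|\le M/H^2$, so that
$|\partial_\sigma g_H|\le\sigma^{-2}$. It therefore suffices to identify an
arbitrary subsequential limit $g$.

Take $\eta(x)=H^{3/2}\eta_0(H^{1/2}x)$, with $\eta_0$ smooth, even, and
compactly supported. Then $\hat\eta$ is bounded and
$\int_p|\hat\eta|\le C\xi^{-3}$. For fields $H'$ comparable with $H$, Lemma 6
and \reff{wick} give
\[
\partial_{H'}\la\Gamma_\eta\ra=[s_0,\Gamma_\eta]
=-\frac1M\int_p\hat\eta\,\Gh_T^2+o(Y).
\]
We integrate from $\sigma_1H$ to $\sigma_2H$ and divide by $H^{1/2}$. The error
vanishes in the limit by \reff{intY}, and \reff{ir} provides dominated
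convergence. Since $\eta_0$ is arbitrary, $\partial_\sigma g=-g^2/M_0$. Hence
\be
1/g(p,\sigma)=D(p)+\sigma/M_0 ,
\label{ric}
\ee
where $D$ is continuous and, by \reff{ir}, $Jp^2\le D\le Jp^2/M_0^2$.

By \reff{zero}, $H^{-1/2}\sum_x\eta(x)G_T^0(x)$ differs by $O(\sigma^{1/2})$
from the same expression at the field $\sigma H$. We let $H\to0$ along the
subsequence and then $\sigma\to0$. This shows that
\be
H\,\Gh_T^0(H^{1/2}p)\to1/D(p)
\label{weak}
\ee
as distributions. Here $\Gh_T^0$ is a function bounded by $1/(J\hat p^2)$.

We next determine $D$ on the axes, using the standard spectral representations
along the axes and the diagonals (see, e.g., Ref.~\cite{ADC}). By (a) and the
Markov property, the state is reflection positive with respect to the planes
$x_1=0$, $x_1=x_2$, and $x_1=x_3$. Fix one of these planes, and Fourier
transform $G_T$ along the lattice layers parallel to it. As a function of the
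layer index, the result is a summable sequence with a positive semidefinite
Hankel matrix. It is thus the moment sequence of a measure $\mu\ge0$ on
$(-1,1)$, and
\[
\Gh_T=\int\frac{1-\zeta^2}{1-2\zeta\cos u+\zeta^2}\,d\mu(\zeta).
\]
Here $u=p_1$, $(p_1-p_2)/2$, or $(p_1-p_3)/2$, respectively, and $\mu$ depends
only on the momentum parallel to the plane. It follows that
$|\partial_u\log\Gh_T|\le2/|\sin u|$, and that $(1-\cos u)\Gh_T$ is
nondecreasing on $[0,\pi]$.

The three directions span $\mathbb R^3$. Hence, in the cone
$|p_2|,|p_3|\le p_1/2$, $0<p_1\le1$, we have $|\nabla\log\Gh_T|\le C/p_1$
uniformly in $H$. In this cone $\Gh_T$ therefore converges locally uniformly to
$\Gh_T^0$, which obeys the same bound. The monotonicity in $u=p_1$ shows that
the limit \reff{stiff} exists, and \reff{ir} gives $JM_0^2\le\rho\le J$. These
statements hold for every $J>J_c$. By equicontinuity, \reff{weak} holds
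pointwise in the cone. Thus
\be
D(p,0,0)=\rho\,p^2/M_0^2 ,
\label{axis}
\ee
and the same holds on the other two axes.

Finally, $G_T\ge0$ implies that $g(p,\sigma)/g(0,\sigma)=(1+M_0D/\sigma)^{-1}$
is a characteristic function for every $\sigma>0$. So is
$e^{-bD}=\lim_k(1+bD/k)^{-k}$, for every $b>0$. Hence $e^{-D}$ is the
characteristic function of an infinitely divisible law on $\mathbb R^3$. By
\reff{axis} its three marginals are Gaussian, so its L\'evy measure vanishes.
Therefore $D$ is a quadratic form, and cubic symmetry gives
$D=\rho p^2/M_0^2$. Inserting this in \reff{ric} proves the lemma. \fin

By Lemma 7 and dominated convergence,
\[
H^{1/2}\mathcal B\to\int\frac{d^3p}{(2\pi)^3}\,\frac{M_0^4}{(\rho p^2+M_0)^2}
=\frac{M_0^{7/2}}{8\pi\rho^{3/2}} .
\]
Together with \reff{bubble} and \reff{intY}, this gives \reff{mainchi}.
Equation \reff{main} follows because $\partial_HM=\chi_L$. Since $I$ was
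arbitrary, the theorem is proved.

We now return to the critical equation of state. What follows is not part of
the theorem. It uses the customary assumptions of scaling, hyperscaling, and
universality. We also assume that the limit $H\to0$ commutes with the scaling
limit, and we identify $\rho$ with the helicity modulus, as in
Refs.~\cite{FBJ,HL}.

Near the coexistence curve, $1+x\approx(M-M_0)/(\beta M_0)$. Comparing
\reff{scal} and \reff{coex} with \reff{main}, we obtain
$c_f=64\pi^2\beta^2B_c^\delta\rho^3/M_0^{\delta+1}$. Let
$\rho\approx\Upsilon_0|t|^\nu$, and let $C^+$ and $f^+$ be the
high-temperature amplitudes of the susceptibility and of the second-moment
correlation length. In terms of the universal ratios
\[
R_\chi=\frac{C^+B^{\delta-1}}{B_c^\delta},\qquad
R_\Upsilon=f^+\Upsilon_0,\qquad
R_B=\frac{C^+}{(f^+)^3B^2},
\]
the result is
\be
c_f\,R_\chi=64\pi^2\beta^2\,R_\Upsilon^3\,R_B .
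\label{cf}
\ee
This relation is implicit in the spin-wave formula of Refs.~\cite{PP,FBJ,HL}.
Its right-hand side involves only zero-field quantities.

We use $R_\Upsilon=0.411(2)$ and $R_B=2.83(1)$ from Ref.~\cite{Has}, and
$\beta=0.34864(7)$ as quoted in Ref.~\cite{KNS}. This gives
$c_fR_\chi=15.1(2)$. With the estimate $R_\chi=1.35(7)$ of Ref.~\cite{CHPRV},
\[
c_f=11.2(6).
\]
This is well above the parametric estimate $4(2)$ and the early Monte Carlo
result $2.85(7)$ \cite{EHMS}. The more recent simulations of Ref.~\cite{KNS},
performed with an improved Hamiltonian, give $\beta c_f^{-1/2}=0.0969(38)$,
i.e., $c_f=12.9(1.0)$. This agrees with our value within about $1.5$ combined
standard deviations. Equation \reff{cf} could also be imposed on the parametric
representations, which would then be constrained at the coexistence curve as
well as in the high-temperature phase.

Two questions remain open. We expect \reff{main} to hold for every $J>J_c$, but
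our argument does not show that the exceptional set in Lemma 3 is empty. Also,
Lemma 1 relies on the Abelian nature of the symmetry, so the Heisenberg model
is not covered.

\end{document}
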